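# Self-generated Tikhonov regularization and the divergence of Nesterov's method for α < 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** The iterates of Nesterov's method with momentum $(k-1)/(k+\alpha-1)$ converge on smooth convex functions with a minimizer when $\alpha\ge3$. We prove that this fails for every $0<\alpha<3$. For $1<\alpha<3$ and any nonempty compact convex set $S\subset\mathbb R^d$ with empty interior, we construct a convex $C^\infty$ function with Lipschitz gradient and solution set $S$. From almost every starting point, the iterates accumulate at every point of $S$. For another smooth convex function, which has minimizers, they almost always tend to infinity. The same functions work for the Nesterov flow.

## 1. Introduction

Call $f:\mathbb R^d\to\mathbb R$ *admissible* if it is convex, has a 1-Lipschitz gradient, and has a minimizer. Nesterov's method with step $s\in(0,1]$ is

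$$x_{-1}=x_0,\qquad y_k=x_k+\beta_k(x_k-x_{k-1}),\qquad x_{k+1}=y_k-s\nabla f(y_k).\tag{NAG}$$

A momentum sequence has *order* $\alpha$ if $\beta_k\in[0,1]$ and $k(1-\beta_k)\to\alpha$. The *standard momentum* is $\beta_0=0$ and $\beta_k=\frac{k-1}{k+\alpha-1}$ for $k\ge1$. The continuous model [15] is

$$\ddot x+\frac\alpha t\dot x+\nabla f(x)=0,\qquad x(0)=x_0,\quad\dot x(0)=0.\tag{AVD}$$

For which $\alpha$ must the iterates converge?

### Previously known results

- For $\alpha>3$, convergence was proved by Chambolle and Dossal [9] for the algorithm, and by Attouch, Chbani, Peypouquet and Redont [4] and May [11] for the flow.
- The case $\alpha=3$, which corresponds to Nesterov's original method [13], was settled in 2025 by Jang and Ryu [10] and by Boţ, Fadili and Nguyen [7].
- For $\alpha<3$, the values converge at rate $O(k^{-2\alpha/3})$; see Attouch, Chbani and Riahi [5] and Apidopoulos, Aujol and Dossal [1].
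- The flow can diverge for $\alpha\le1$, by Cabot, Engler and Gadat [8]. The range $1<\alpha<3$ was left open in [10]. Very recently, Morteza [12] showed that for $0<\alpha<3$ convergence of the **flow** cannot be guaranteed for differentiable convex objectives. I know that preprint only through excerpts, and nothing below uses it.

Divergence of the flow does not imply divergence of the algorithm. The flow approximates (NAG) on bounded time intervals as $s\to0$. At fixed $s$, evaluating the gradient at $y_k$ supplies additional damping. To my knowledge, the question for the algorithm has remained open for $1<\alpha<3$.

### New results

A *scheme* is either (NAG) with a given step and a given momentum sequence of order $\alpha\in(1,3)$, or (AVD) with a given $\alpha\in(1,3)$. The set $\Sigma$ of schemes carries the Borel structure of its parameters, with the product topology on momentum sequences. A *run* is an element of $\mathbb R^d\times\Sigma$, that is, a starting point and a scheme. Given $f$, its *orbit* is $(x_k)$ or $x(\cdot)$.

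Fix any Borel probability measure $\nu$ on $\Sigma$. "Almost every run" refers to $\mathrm{Lebesgue}\otimes\nu$.

**Theorem 1.** *Let $d\ge2$, and let $S\subset\mathbb R^d$ be nonempty, compact and convex, with empty interior. There is an admissible $f\in C^\infty(\mathbb R^d)$ with $\operatorname{argmin}f=S$ such that, for almost every run, the set of cluster points of the orbit is exactly $S$.*

**Theorem 2.** *There is an admissible $f\in C^\infty(\mathbb R^2)$, whose minimizers form a half-line, such that for almost every run the norm of the orbit tends to infinity.*

A point mass $\nu$ gives divergence of any one prescribed scheme from almost every $x_0$. A suitable mixture gives a single function that defeats the flow and the standard algorithm for almost every $(\alpha,s)$, and also any prescribed countable family of schemes.

**Corollary 3 (the threshold).** *Fix $s\in(0,1]$ and $\alpha>0$. With the standard momentum, (NAG) converges for every admissible function and every starting point if and only if $\alpha\ge3$.*

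**Corollary 4 (classification).** *Fix a scheme and a nonempty compact convex $S\subset\mathbb R^d$. All orbits converge, for all admissible $f$ with $\operatorname{argmin}f=S$, if and only if $S$ is a point or has nonempty interior. In dimension one, all orbits converge for every admissible $f$.*

Thus dimension two is the smallest possible. The main advance over [12] is the passage to the algorithm. For the flow, I believe the combination of $C^\infty$ regularity, a globally Lipschitz gradient, a prescribed cluster set and almost every starting point is also new.

### The idea

Attouch and Chbani [3] add a Tikhonov term $\epsilon(t)x$ to (AVD). They show that if $\epsilon$ vanishes slowly enough, the term steers the trajectory within the solution set. Precisely, $\liminf|x(t)-p|=0$, where $p$ is the minimizer nearest the origin.

We make the *unregularized* method generate such a term itself. Write $x=(u,w)$, with $w$ transverse to $S$. If $w$ vibrates across a thin convex lens centred at $a$, then $u$ satisfies exactly

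$$\ddot u+\frac\alpha t\dot u+\epsilon(t)(u-a)=0,\qquad\epsilon(t)\ge0.$$

That transverse vibration produces a tangential force is classical in mechanics [14]. We show that for $\alpha<3$ the induced coefficient is strong enough to bring $u$ close to $a$. It is neither prescribed nor monotone, so the selection property needs a new proof (Section 3).

As in [3], we obtain only a close visit, but that suffices. We superpose infinitely many lenses with different centres, each acting on a much longer time scale than the previous one.

## 2. Solution sets with interior

Sections 2 and 4 give the proofs for the algorithm. Section 5 gives them for the flow. Throughout Sections 2–6, $1<\alpha<3$ and
$$c=1/(\alpha-1).$$

Following [2], put $t_k=\sum_{j\ge k}\prod_{i=k+1}^j\beta_i$. If $1<\alpha_1<\alpha<\alpha_2$, then $(1-1/i)^{\alpha_2}\le\beta_i\le(1-1/i)^{\alpha_1}$ for large $i$. For large $k$, the product therefore lies between $(k/j)^{\alpha_2}$ and $(k/j)^{\alpha_1}$. Hence $t_k$ is finite, and

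$$t_k=1+\beta_{k+1}t_{k+1}\ge1,\qquad t_k/k\to c,\qquad t_{k+1}-t_k=(1-\beta_{k+1})t_{k+1}-1\to c.$$

Define $z_k=x_k+t_k(y_k-x_k)$. Then

$$y_k=\Big(1-\frac1{t_k}\Big)x_k+\frac{z_k}{t_k},\qquad x_{k+1}=\Big(1-\frac1{t_k}\Big)x_k+\frac{z_{k+1}}{t_k},\qquad z_{k+1}=z_k+t_k(x_{k+1}-y_k).\tag{1}$$

Put $A_k=t_k(t_k-1)$. Fix $\gamma\ge1$, depending on the scheme, such that $A_{k+1}\le A_k+\gamma t_k$ for all $k$.

Let $f\ge0$ be admissible. Consider a perturbed step $x_{k+1}=y_k-g_k-h_k$ with $g_k=\nabla f(y_k)$, and reference points satisfying $p_{k+1}=p_k-t_kh_k$. The descent lemma gives
$$f(x_{k+1})\le f(y_k)-\tfrac12|g_k|^2+\tfrac12|h_k|^2.$$
We also have $z_{k+1}-p_{k+1}=z_k-p_k-t_kg_k$ and $z_k=y_k+(t_k-1)(y_k-x_k)$. Expand the square and use $\langle g_k,y_k-x_k\rangle\ge f(y_k)-f(x_k)$. For every $B\ge t_k^2$ this yields

$$\begin{aligned}Bf(x_{k+1})+\tfrac12|z_{k+1}-p_{k+1}|^2\le{}&A_kf(x_k)+\tfrac12|z_k-p_k|^2+(B-A_k)f(y_k)\\&-t_k\langle g_k,y_k-p_k\rangle+\tfrac B2|h_k|^2.\end{aligned}\tag{2}$$

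Set $V_k=A_kf(x_k)+\frac12|z_k-p_k|^2$ and take $B=A_k+\gamma t_k\in[t_k^2,\gamma t_k^2]$. Then

$$V_{k+1}\le V_k-t_k\big(\langle g_k,y_k-p_k\rangle-\gamma f(y_k)\big)+\tfrac\gamma2t_k^2|h_k|^2.\tag{3}$$

For $f$ with minimum $0$ and zero set $C$, consider the condition

$$\operatorname{dist}(x,C)\to0\quad\text{whenever}\quad f(x)\to0.\tag{G}$$

By convexity, it holds automatically if $C$ is compact or $d=1$.

**Lemma 5.** *Let $f$ be admissible, with minimum $0$ and zero set $C$, and assume (G). For every run:*

*(a) $\operatorname{dist}(x_k,C)\to0$.*

*(b) If $C$ has nonempty interior, then $x_k$ and $z_k$ converge to the same point $P\in C$, and $k^2f(x_k)\to0$.*

*Proof.* Replacing $f$ by $sf$, assume $s=1$. Take $h_k=0$ and $p_k=p\in C$.

(a) Let $U_k=t_{k-1}^2f(x_k)+\frac12|z_k-p|^2$. Apply (2) with $B=t_k^2$, and use $f(y_k)\le\langle g_k,y_k-p\rangle$. This gives
$$U_{k+1}\le\max\{1,A_k/t_{k-1}^2\}\,U_k=\Big(1+\frac{3-\alpha+o(1)}k\Big)U_k.$$
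Since $3-\alpha<2$, we get $U_k=o(k^2)$. Thus $f(x_k)\to0$, which proves (a).

It also follows that $z_k=o(k)$. By (1), $x_k=o(k)$ and $y_k-x_k=(z_k-x_k)/t_k\to0$. Hence $\operatorname{dist}(y_k,C)\to0$.

(b) We use the classical interior-ball argument, as in [4]. Choose $p$ so that $C$ contains the closed ball of radius $r>0$ about $p$. Convexity gives
$$\langle g_k,y_k-p\rangle\ge r|g_k|,\qquad f(y_k)\le|g_k|\operatorname{dist}(y_k,C).$$
By (3), $V_{k+1}\le V_k-\frac r2t_k|g_k|$ for large $k$. So $V_k$ converges and $\sum t_k|g_k|<\infty$.

By (1), $z_k$ converges to some $P$. Since $\sum1/t_k=\infty$, also $x_k\to P$, and $P\in C$ by (a). Therefore $A_kf(x_k)$ converges. Its limit is zero because $\sum t_kf(x_{k+1})\le\sum t_kf(y_k)<\infty$. ∎

## 3. Vibration generates a Tikhonov term

Let $\varphi\in C^\infty(\mathbb R)$ vanish on $(-\infty,0]$, with $\varphi''(r)$ proportional to $e^{-1/(r(1-r))}$ on $(0,1)$ and zero elsewhere. Normalize it so that $\varphi'=1$ on $[1,\infty)$. Then $\varphi$ is convex, nondecreasing, and positive on $(0,\infty)$. Moreover,

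$$r-1\le\varphi(r)\le\max(r,0),\qquad0\le r\varphi'(r)-\varphi(r)=\int_0^rv\varphi''(v)\,dv\le\varphi'(r).\tag{4}$$

**Lemma 6.** *Let $q:\mathbb R\to[0,\infty)$ be convex and smooth, with $q'$ and $q''$ bounded. Let $\rho_1<\rho_0$ satisfy $q'(\rho_1)>0$ and $q(\rho_0)\le\frac12$, and let $w_0\ne0$. Put*
$$F_\varepsilon(\rho,w)=\varepsilon\sum_\pm\varphi\Big(\pm\frac w\varepsilon-1+q(\rho)\Big).$$
*Let $(\rho(\tau),w(\tau))$ solve (AVD) for $F_\varepsilon$, starting from $(\rho_0,w_0)$. For every sufficiently small $\varepsilon>0$ there is a finite $T$ with $\rho(T)=\rho_1$ and*

$$\rho_1\le\rho(\tau)<\rho_0,\qquad-\tfrac45\le w(\tau)/w_0<1\qquad(0<\tau\le T).\tag{5}$$

*Proof.* By symmetry assume $w_0>0$, and take $\varepsilon<w_0/4$. Write $F=F_\varepsilon$ and $\sigma=\sum_\pm\varphi'(\pm w/\varepsilon-1+q(\rho))\ge0$. The first coordinate satisfies the Tikhonov-type equation

$$\ddot\rho+\frac\alpha\tau\dot\rho+\varepsilon\sigma(\tau)\,q'(\rho)=0.\tag{6}$$

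Let $T\in(0,\infty]$ be the first time that $\rho=\rho_1$. All estimates below are for times up to $T$. There $q'(\rho)>0$, and $\sigma(0)=1$, so (6) gives $\dot\rho<0$ for $\tau>0$.

Consequently $0\le q(\rho)\le\frac12$. With $r=|w|/\varepsilon-1+q(\rho)$, we then have $F=\varepsilon\varphi(r)$, $\sigma=\varphi'(r)\le1$ and $w\,\partial_wF=\sigma|w|$. From (4) and (6),

$$|w|-2\varepsilon\le F\le|w|,\qquad0\le\sigma|w|-F\le2\varepsilon\sigma,\qquad|\dot\rho|\le\varepsilon\tau q'(\rho_0).\tag{7}$$

The energy $E=F+\frac12(\dot\rho^2+\dot w^2)$ satisfies $\dot E=-\frac\alpha\tau(\dot\rho^2+\dot w^2)$.

*Step 1: the range of $w$.* We have $\partial_wF=1$ when $w\ge2\varepsilon$. Thus $w=w_0-\frac{\tau^2}{2(\alpha+1)}$ until $w$ reaches $w_0/2$. At that moment,
$$E\le\frac{w_0}2+\frac{w_0}{2(\alpha+1)}+O(\varepsilon^2)\le\frac34w_0+O(\varepsilon^2).$$
Afterwards $|w|\le E+2\varepsilon\le\frac45w_0$, if $\varepsilon$ is small. This proves (5).

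It remains to exclude $T=\infty$ for small $\varepsilon$. Suppose $T=\infty$.

*Step 2: the Tikhonov coefficient has bounded weighted integral.* Let $\zeta=\rho+c\tau\dot\rho$. By (6), $\dot\zeta=-c\tau\varepsilon\sigma q'(\rho)\le0$. If $\zeta$ ever fell below $\rho_1$, then $c\tau\dot\rho=\zeta-\rho$ would stay below a negative constant, forcing $\rho\to-\infty$. Hence $\rho_1\le\zeta\le\rho\le\rho_0$.

With $\ell=\rho_0-\rho_1$, this gives $c\tau|\dot\rho|\le\ell$ and

$$\int_0^\infty\tau\varepsilon\sigma\,d\tau\le\frac\ell{c\,q'(\rho_1)},\qquad\int_0^\infty\tau\dot\rho^2\,d\tau\le\frac{\ell^2}c.\tag{8}$$

*Step 3: an energy identity.* Put $\lambda=2\alpha/3$ and $\theta=2-\lambda$. Since $\alpha<3$, we have $\theta>0$. Consider the following variant of the Lyapunov function of [5]:
$$Q=\tau^2E+\lambda\tau w\dot w+\tfrac12\lambda(\alpha-1)w^2.$$
On differentiating, the terms in $w\dot w$ cancel, leaving
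$$\dot Q=2\tau E-\alpha\tau(\dot\rho^2+\dot w^2)+\lambda\tau\dot w^2-\lambda\tau\sigma|w|.$$
Since $\alpha-\lambda=\lambda/2$, this is

$$\dot Q=\theta\tau E-D,\qquad D:=\lambda\tau\big(\dot\rho^2+\sigma|w|-F\big)\ge0.\tag{9}$$

By (7) and (8), $\int_0^\infty D\le M$ for a constant $M$ independent of $\varepsilon$.

*Step 4: an upper bound.* Since $F\le\sigma w_0$, (8) shows that $\int_0^\infty\tau F<\infty$. The identity
$$(\tau^2E)'=2\tau F-(\alpha-1)\tau(\dot\rho^2+\dot w^2)$$
then gives $\int_0^\infty\tau E<\infty$. So $\tau_j^2E(\tau_j)\to0$ along some sequence $\tau_j\to\infty$. Since $|w|\le w_0$, it follows that $\limsup Q(\tau_j)\le Q(0)$. Integrating (9) gives a bound uniform in $\varepsilon$:

$$\int_0^\infty\tau E\,d\tau\le M/\theta.\tag{10}$$

*Step 5: a lower bound.* The number $\kappa=Q(0)/(4+8w_0)$ is positive and independent of $\varepsilon$. Fix $R>1$ with $\kappa\log R>M/\theta$.

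By (7), $D=O(\varepsilon)$ uniformly on $[0,R]$. Hence $Q\ge Q(0)-O(\varepsilon)$ there, by (9). On the other hand, $w^2\le w_0(E+2\varepsilon)$, so for $\tau\ge1$,
$$Q\le2\tau^2E+4w^2\le(2+4w_0)\tau^2E+8w_0\varepsilon.$$
For small $\varepsilon$ we conclude that $\tau^2E\ge\kappa$ on $[1,R]$. Then $\int_1^R\tau E\ge\kappa\log R$, contradicting (10). ∎

## 4. Restarting an orbit that has settled

Let $\mathcal W$ be the class of finite sums $\sum_j\kappa_j\varphi(\psi_j)$. Here $\kappa_j>0$, and each $\psi_j:\mathbb R^d\to\mathbb R$ is convex and $C^\infty$, with all derivatives of positive order bounded. Members of $\mathcal W$ are nonnegative and convex, and their derivatives of positive order are bounded.

These functions are arbitrarily flat, in a sense close to that of [6]. Let $f\in\mathcal W$ have zero set $C$, let $P\in C$, and let $\gamma\ge1$. Then there is a ball $U$ about $P$ such that

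$$\langle\nabla f(y),y-p\rangle\ge\gamma f(y)\qquad(y\in U,\ p\in C).\tag{11}$$

To see this, note that $r^{-\gamma}\varphi''(r)$ increases for small $r>0$. Integration gives $\varphi'(vr)\le v^{\gamma+1}\varphi'(r)$ for $0\le v\le1$, and then $(\gamma+2)\varphi(r)\le r\varphi'(r)$. Also, $\psi_j\le0$ on $C$. So for $y$ near $P$, convexity gives
$$\varphi'(\psi_j(y))\langle\nabla\psi_j(y),y-p\rangle\ge\varphi'(\psi_j(y))\,\psi_j(y)\ge\gamma\varphi(\psi_j(y)).$$
Summing with weights $\kappa_j$ proves (11).

The next lemma shows that, after a very weak term $\eta^2F$ is added, the orbit first settles and then follows the flow of $F$. The settling point may lie on the boundary of $C$.

**Lemma 7.** *Let $f\in\mathcal W$ be admissible and satisfy (G), and suppose its zero set $C$ has nonempty interior. Fix a run, and let $P$ be the limit of its orbit for $f$. Let $F\in\mathcal W$, and let $X$ solve (AVD) for $F$, with the same $\alpha$ and with $X(0)=P$. Suppose that, for some $r,T>0$:*

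*(i) $P-r\nabla F(P)\in\operatorname{int}C$;*

*(ii) $X(\tau)\in\operatorname{int}C$ for $0<\tau\le T$.*

*Then the orbit $x^\eta$ of the same run for $f+\eta^2F$ satisfies*
$$x^\eta_{\lfloor T/(\eta\sqrt s)\rfloor}\to X(T)\qquad(\eta\downarrow0).$$
*For a continuous run, the conclusion is $x^\eta(T/\eta)\to X(T)$.*

*Proof.* Replacing $f$ by $sf$ and $\eta$ by $\eta\sqrt s$, assume $s=1$. We drop the superscript $\eta$. All $o(\cdot)$ terms refer to $\eta\to0$ and are uniform in the index $k$.

Each fixed iterate depends continuously on $\eta$. By Lemma 5(b), we can choose integers $m=m(\eta)\to\infty$ growing so slowly that
$$\eta m\to0,\qquad x_m\to P,\qquad z_m\to P,\qquad A_mf(x_m)\to0.$$
For $k\ge m$ put
$$h_k=\eta^2\nabla F(y_k),\qquad p_k=P-\sum_{j=m}^{k-1}t_jh_j,\qquad e_k=z_k-p_k,\qquad\bar e_k=\max_{m\le j\le k}|e_j|.$$
Then (3) applies, $V_m=o(1)$, and

$$e_{k+1}=e_k-t_k\nabla f(y_k).\tag{12}$$

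Fix $\Lambda$ with $t_k\le\Lambda k$ for $k\ge1$.

*Step 1: leaving the boundary.* Choose a closed ball $U$ of radius $r_0$ about $P$ on which (11) holds and $P-r\nabla F(y)\in C$ for all $y\in U$. This is possible by (i). Choose $\tau_0\in(0,T)$ with
$$\Lambda\tau_0^2\le r,\qquad\Lambda\tau_0^2\sup|\nabla F|\le r_0/2.$$
Let $k_0=\lfloor\tau_0/\eta\rfloor$. Then $\eta^2\sum_{j=m}^{k_0}t_j\le\Lambda\tau_0^2$, so $|p_k-P|\le r_0/2$ for $m\le k\le k_0$.

For small $\eta$ we have $x_m,z_m\in U$. Suppose $x_j,z_j\in U$ for $m\le j\le k$, where $k<k_0$. By (1), $y_j\in U$ for these $j$. Each such $p_j$ is a convex combination of $P$ and points $P-r\nabla F(y_i)$ with $m\le i<j$, so it lies in $C$. Now (3) and (11) give
$$\tfrac12|e_{k+1}|^2\le V_m+\tfrac\gamma2\eta^4\sup|\nabla F|^2\sum_{j=m}^{k_0}t_j^2=V_m+O(\eta)=o(1).$$
For small $\eta$, this implies $z_{k+1}\in U$, and then $x_{k+1}\in U$ by (1). By induction, $\bar e_{k_0}=o(1)$.

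*Step 2: comparison with the flow.* Put $Z=X+c\tau\dot X$, so that $\dot Z=-c\tau\nabla F(X)$. Write $X_k=X(k\eta)$, $Z_k=Z(k\eta)$ and $N=\lfloor T/\eta\rfloor$. For $m\le k<N$,
$$X_{k+1}-X_k=\eta\dot X(k\eta)+o(\eta),\qquad Z_{k+1}-X_k=ck\eta\dot X(k\eta)+O(\eta).$$
Since $m\to\infty$, we also have $t_k=ck(1+o(1))$ and $1/t_k=o(1)$. Hence

$$X_{k+1}=\Big(1-\frac1{t_k}\Big)X_k+\frac{Z_{k+1}}{t_k}+o(\eta),\qquad Z_{k+1}=Z_k-\eta^2t_k\nabla F(X_k)+o(\eta).\tag{13}$$

Let $d_k=\max_{m\le j\le k}|z_j-Z_j|$. Compare the first formula of (13) with the convex combinations in (1). There are at most $T/\eta$ steps, and $x_m-X_m=o(1)$. Therefore
$$|x_k-X_k|\le d_k+o(1),\qquad|y_k-X_k|\le d_k+o(1).$$
Summing the second formula of (13), and using $Z_m\to P$, gives
$$z_k-Z_k=e_k-\eta^2\sum_{j=m}^{k-1}t_j\big(\nabla F(y_j)-\nabla F(X_j)\big)+o(1).$$
Thus $d_k\le\bar e_k+o(1)+L\eta\sum_{j=m}^{k-1}d_j$, where $L=\Lambda T\operatorname{Lip}(\nabla F)$. The discrete Gronwall inequality yields

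$$\max\{|x_k-X_k|,\,|y_k-X_k|\}\le e^{LT}\bar e_k+o(1)\qquad(m\le k\le N).\tag{14}$$

*Step 3: the interior.* By (ii), the compact set $X([\tau_0/2,T])$ has positive distance from the complement of $C$. Suppose $k_0\le k<N$ and $\bar e_k=\bar e_{k_0}$. For small $\eta$, (14) gives $y_k\in C$, so $e_{k+1}=e_k$ by (12). By induction, $\bar e_N=\bar e_{k_0}=o(1)$. Now (14) proves the lemma. ∎

## 5. Lemmas 5 and 7 for the flow

Equation (AVD) is equivalent to

$$\dot x(t)=-\int_0^t(v/t)^\alpha\,\nabla f(x(v))\,dv,\qquad x(0)=x_0.\tag{15}$$

For Lipschitz $\nabla f$, Picard iteration gives a unique global solution, continuous in $(x_0,\alpha)$.

Consider the flow of $f+\eta^2F$, allowing $\eta=0$, and put $z=x+ct\dot x$. The analogue of (1) is
$$\dot z=-ct\big(\nabla f(x)+\eta^2\nabla F(x)\big),\qquad(t^{\alpha-1}x)'=(\alpha-1)t^{\alpha-2}z.$$
In particular, for $t\ge m$, the point $x(t)$ is a weighted average of $x(m)$ and the values of $z$ on $[m,t]$.

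Let $\dot p=-ct\eta^2\nabla F(x)$ and $V=c^2t^2f(x)+\frac12|z-p|^2$. Direct differentiation gives the analogue of (3):

$$\dot V=-ct\big(\langle\nabla f(x),x-p\rangle-2cf(x)\big).\tag{16}$$

*Proof of Lemma 5.* Take $\eta=0$ and $p\in C$ constant. By (16) and convexity, $\dot V\le(3-\alpha)V/t$. Thus $V=o(t^2)$ and $f(x(t))\to0$, which proves (a).

If $C$ contains a ball of radius $r$ about $p$, then as before $\dot V\le-\frac12crt|\nabla f(x)|$ for large $t$. So $V$ and $z$ converge, and $x$ has the same limit as $z$. Then $t^2f(x)$ converges. Its limit is zero because $\int tf(x)\,dt<\infty$.

*Proof of Lemma 7.* Choose $m(\eta)$ as before, and put $p(m)=P$ and $e=z-p$. Then $\dot e=-ct\nabla f(x)$.

Choose $U$ and $\tau_0$ as in Step 1, with $\gamma=2c$ and $\Lambda=c$. On $[m,\tau_0/\eta]$, as long as $x$ stays in $U$, we have $p\in C$ and $\dot V\le0$. Hence $|e|=o(1)$, and both $z$ and $x$ stay within $r_0/2+o(1)$ of $P$. So $x$ cannot reach $\partial U$, and $e=o(1)$ on the whole interval.

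The curve $X(\eta t)$ solves (AVD) for $\eta^2F$ exactly. Therefore $x(t)-X(\eta t)$ is a weighted average of its value at $m$ and the values $z(v)-Z(\eta v)$ for $v\in[m,t]$. Also,
$$z(t)-Z(\eta t)=e(t)-c\eta^2\int_m^tv\big(\nabla F(x(v))-\nabla F(X(\eta v))\big)\,dv+o(1).$$
Gronwall's inequality gives $|x(t)-X(\eta t)|\le e^{LT}\max_{[m,t]}|e|+o(1)$ on $[m,T/\eta]$.

Finally, $e$ is constant while $x\in C$. By (ii) and the last estimate, $x$ is in the interior of $C$ at time $\tau_0/\eta$ and cannot reach $\partial C$ on $[\tau_0/\eta,T/\eta]$. Thus $e=o(1)$ up to time $T/\eta$, and the conclusion follows. ∎

## 6. Proof of Theorems 1 and 2

### Setup

Write $x=(u,w)\in\mathbb R^{d-1}\times\mathbb R$. We define nested polyhedra $K_n$, targets $\Gamma_n$ and convex functions $q_n$.

*For Theorem 1.* After a rigid motion, $S=K\times\{0\}$. Choose compact convex polytopes $K_1\supset K_2\supset\cdots$ in $\mathbb R^{d-1}$ with $K\subset\operatorname{int}K_n$ and $\bigcap K_n=K$. Choose $a_n\in K$ so that every tail of $(a_n)$ is dense in $K$. Put
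$$\Gamma_n=\{u:|u-a_n|\le1/n\},\qquad q_n(u)=\kappa\sqrt{1+|u-a_n|^2},$$
where $\kappa>0$ is so small that every $q_n\le\frac12$ on $K_1$.

*For Theorem 2.* Take $d=2$ and
$$K=(-\infty,0],\qquad K_n=(-\infty,1/n],\qquad\Gamma_n=(-\infty,-n],\qquad q_n(u)=\tfrac15\big(u+\sqrt{1+u^2}\big).$$
Again $0\le q_n\le\frac12$ on $K_1$.

Let $J$ be a nondegenerate compact interval. Describe $C=K_n\times J$ by its facet inequalities $\ell_j\le0$, and put $H_C=\sum_j\varphi(\ell_j)\in\mathcal W$. This function has zero set $C$ and satisfies (G). For Theorem 1, this follows from compactness. For Theorem 2, it is immediate from the three inequalities defining the half-strip.

Let $\mu$ be the product of a standard Gaussian measure and $\nu$. It has the same null sets as $\mathrm{Lebesgue}\otimes\nu$. Write
$$\|g\|_n=|g(0)|+\sum_{j=1}^{n+1}\sup\|\nabla^jg\|.$$

We need one stability estimate. Suppose two 1-Lipschitz gradients differ everywhere by at most $\delta$. Then, for every run, the distance $\Delta$ between the two orbits satisfies

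$$\Delta\le7^N\delta\qquad\text{up to time }N.\tag{17}$$

For (NAG), this follows from $\Delta_{k+1}\le4\Delta_k+2\Delta_{k-1}+\delta$. For (AVD), (15) gives $\Delta(t)\le\delta(\cosh t-1)$.

### The induction

We construct $f_1\le f_2\le\cdots$ in $\mathcal W$, each satisfying (G), with zero sets $C_n=K_n\times J_n$. We also construct numbers $\delta_n>0$ with
$$\|f_{n+1}-f_n\|_n\le\delta_n,\qquad\delta_{n+1}\le\delta_n/2.$$
Start with $J_1=[-1,1]$ and $\delta_1=\frac18$. Let $f_1$ be a positive multiple of $H_{C_1}$ with $\|f_1\|_1\le\frac14$. The bounds above ensure that every $f_n$ has Hessian norm at most $\frac12$.

Suppose $f_n$, $J_n$ and $\delta_n$ are given. By Lemma 5, the orbit of each run for $f_n$ has a limit $P=(u_*,w_*)\in C_n$. This limit is a Borel function of the run.

Let $l$ be the half-length of $J_n$. The distribution of $w_*$ has at most countably many atoms. So we can choose $b$ within $l/10$ of the midpoint of $J_n$ such that $\mu\{w_*=b\}=0$. Define
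$$F_\varepsilon(u,w)=\varepsilon\sum_\pm\varphi\Big(\pm\frac{w-b}\varepsilon-1+q_n(u)\Big)\in\mathcal W.$$
Let $\mathcal A(\varepsilon,\eta)$ be the open set of runs whose orbit for $f_n+\eta^2F_\varepsilon$ satisfies $\operatorname{dist}(u,\Gamma_n)<1/n$ at some time $\ge n$.

**Claim.** *Fix a run with $w_*\ne b$. For every sufficiently small $\varepsilon$, the run belongs to $\mathcal A(\varepsilon,\eta)$ for all sufficiently small $\eta$.*

*Proof.* If $u_*\in\Gamma_n$, the orbit for $f_n$ already makes the required visit. The visit persists for small $\eta$ by (17).

Suppose $u_*\notin\Gamma_n$, and let $X$ be the flow of $F_\varepsilon$ starting from $P$. We identify $X$ with the planar solution of Lemma 6, with $w_0=w_*-b$.

- For Theorem 1, put $\rho_0=|u_*-a_n|$, $\xi=(u_*-a_n)/\rho_0$, $\rho_1=1/n$ and $q(\rho)=\kappa\sqrt{1+\rho^2}$. Along the plane $\{(a_n+\rho\xi,\,b+w)\}$, the gradient of $F_\varepsilon$ is tangent to that plane. By uniqueness, $X$ is the planar solution.
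- For Theorem 2, take $\rho=u$, $\rho_0=u_*$, $\rho_1=-n$, $q=q_n$ and $\xi=1$.

For small $\varepsilon$, Lemma 6 gives $T>0$ such that the $u$-component of $X(T)$ lies in $\Gamma_n$. We now check the hypotheses of Lemma 7.

Let $0<\tau\le T$. By (5), the $u$-component of $X(\tau)$ lies in $\operatorname{int}K_n$. Indeed, it has moved strictly toward the interior point $a_n$ in the first case, and strictly to the left in the second.

The $w$-component is $b+v(w_*-b)$ for some $v\in[-\frac45,1)$. If $v\ge0$, it lies in $\operatorname{int}J_n$ by convexity. If $v<0$, its distance from the midpoint of $J_n$ is at most
$$\frac l{10}+\frac45\cdot\frac{11l}{10}<l.$$
This proves (ii).

For small $\varepsilon$ we have
$$-\nabla F_\varepsilon(P)=\big(-\varepsilon q'(\rho_0)\xi,\ -\operatorname{sign}(w_*-b)\big).$$
Each component points toward an interior point of the corresponding factor of $C_n$, which proves (i). Lemma 7 now gives the required visit, at a time tending to infinity as $\eta\to0$. ∎

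By the claim and two applications of Fatou's lemma,
$$\liminf_{i\to\infty}\ \liminf_{j\to\infty}\ \mu\big(\mathcal A(1/i,1/j)\big)=1.$$
Choose $\varepsilon$, and then $\eta$, so that
$$\mu(\mathcal A(\varepsilon,\eta))>1-2^{-n},\qquad\|\eta^2F_\varepsilon\|_n\le\delta_n/2.$$
Put $\hat f_n=f_n+\eta^2F_\varepsilon$. By continuity of measure, there is a finite $N_n$ such that

$$\mu\big\{\text{the orbit for }\hat f_n\text{ has }\operatorname{dist}(u,\Gamma_n)<1/n\text{ at some time in }[n,N_n]\big\}>1-2^{-n}.\tag{18}$$

Set $\delta_{n+1}=\min\{\delta_n/2,\ 7^{-N_n}/(3n)\}$. Let $J_{n+1}\subset J_n$ be the closed interval centred at $b$ with half-length $\min(\varepsilon,l)/2$. Since $q_n\le\frac12$ on $K_1$, the function $\hat f_n$ vanishes on $C_{n+1}=K_{n+1}\times J_{n+1}$.

Finally, put $f_{n+1}=\hat f_n+\eta'H_{C_{n+1}}$, where $\eta'>0$ satisfies $\|\eta'H_{C_{n+1}}\|_n\le\delta_{n+1}$. Then $f_{n+1}$ has zero set $C_{n+1}$, satisfies (G), and obeys $\|f_{n+1}-f_n\|_n\le\delta_n$. This completes the induction.

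### Passing to the limit

The functions $f_n$ converge locally uniformly, with all derivatives, to a convex $C^\infty$ function $f\ge0$ with $\|\nabla^2f\|\le\frac12$. Since the sequence is increasing, the zero set of $f$ is
$$\bigcap_nC_n=K\times\{b_\infty\},\qquad\text{where }\{b_\infty\}=\bigcap_nJ_n.$$
Moreover,
$$\sup|\nabla f-\nabla\hat f_n|\le\delta_{n+1}+\sum_{j\ge n+1}\delta_j\le3\delta_{n+1}.$$
By (17), the orbits for $f$ and $\hat f_n$ differ by at most $1/n$ up to time $N_n$. By (18) and the Borel–Cantelli lemma, the orbit for $f$ of almost every run has the following property:

$$\text{for every large }n,\quad\operatorname{dist}(u,\Gamma_n)<2/n\ \text{ at some time}\ge n.\tag{19}$$

*Theorem 1.* By Lemma 5(a), the distance from the orbit to $K\times\{b_\infty\}$ tends to zero. By (19), for every large $n$, the component $u$ comes within $3/n$ of $a_n$ at some time $\ge n$. Every tail of $(a_n)$ is dense in $K$, so the cluster set is exactly $K\times\{b_\infty\}$. Translate $f$ in the $w$-direction so that $b_\infty=0$. Translations and rigid motions preserve Lebesgue null sets, so the theorem follows.

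*Theorem 2.* Every summand of $f$ is nondecreasing in $u$, so $\partial_uf\ge0$. By induction,
$$u_{k+1}-u_k=\beta_k(u_k-u_{k-1})-s\,\partial_uf(y_k)\le0.$$
For the flow, (15) gives $\dot u\le0$. Together with (19), this shows that $u\to-\infty$ for almost every run. ∎

## 7. Proof of the corollaries

*Corollary 4.* Lemma 5(a) gives convergence when $S$ is a point, and Lemma 5(b) gives it when $S$ has interior. In dimension one these cases are exhaustive, and (G) always holds. Every other compact $S$ has empty interior and more than one point, so Theorem 1 gives nonconvergent orbits. ∎

*Corollary 3.* Jang and Ryu [10] prove that (NAG) converges for an $L$-smooth convex function on $\mathbb R^d$ with a minimizer, with step $1/L$ and $\beta_{k+1}=(t_k-1)/t_{k+1}$, whenever
$$t_0=1,\qquad t_{k+1}^2-t_{k+1}\le t_k^2,\qquad t_k\to\infty.$$
For $\alpha\ge3$, apply this with $L=1/s$ and $t_k=1+k/(\alpha-1)$. For $1<\alpha<3$, apply Theorem 1 to a segment in $\mathbb R^2$.

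For $0<\alpha\le1$ there is an elementary example, analogous to the one for the flow in [8]. Let $f(x)=\kappa(\varphi(x-1)+\varphi(-x-1))$ on $\mathbb R$, with $\kappa>0$ so small that $f''\le\frac12$. The map $G(y)=y-sf'(y)$ is strictly increasing and fixes $[-1,1]$ pointwise.

Suppose $x_k\to P$. Then $y_k\to P$ and $f'(P)=0$, so $P\in[-1,1]$. By symmetry assume $P>-1$. For large $k$ we have $f'(y_k)\ge0$, so $v_k=x_k-x_{k-1}$ satisfies $v_{k+1}\le\beta_kv_k$.

For fixed $k\ge2$, the products $\prod_{i=k}^j\beta_i$ have order $j^{-\alpha}$ and are not summable. A negative $v_k$ with $k$ large would therefore force $x_j\to-\infty$. Hence $v_k\ge0$ eventually. Then $G(y_k)=x_{k+1}\le P\le1$, so $f'(y_k)=0$ and $v_{k+1}=\beta_kv_k$. Nonsummability now forces $v_k=0$ eventually.

If $x_{k+1}=x_k=P$ with $k\ge2$, injectivity of $G$ gives $y_k=P$, and hence $x_{k-1}=P$. Going backwards, $G(x_0)=x_1=P$, so $x_0=P$. Thus every orbit starting outside $[-1,1]$ fails to converge. ∎

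Since (NAG) is FISTA with zero nonsmooth part, all of these counterexamples apply to FISTA with the same momentum.
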